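# Convergence of the second largest and the smallest eigenvalue of random graphs with arbitrary degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Friedman's second eigenvalue theorem from regular graphs to arbitrary degree sequences. If all degrees are at least $\delta\ge3$, then with probability tending to one every nontrivial eigenvalue of the random walk on the configuration model has modulus at most $2\sqrt{\delta-1}/\delta+o(1)$. No upper bound or moment condition on the degrees is needed. The constant is the exact limit whenever a positive fraction of the half-edges belongs to vertices of degree $\delta$. The same holds for uniform simple graphs under a condition that covers every degree distribution with finite mean. We also find the limits of the algebraic connectivity and, for bounded degrees, of the second adjacency eigenvalue, and we show that almost all regular graphs of nearly Erdős–Sachs girth are almost Ramanujan.

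The proof treats the normalized adjacency matrix as a sample correlation matrix. It combines self-normalization, in the spirit of Heiny and Mikosch, with non-backtracking walks and a stopping argument for expected characteristic polynomials. Only paths of bounded length have to be counted.

## 1. Introduction and notation

The spectral gap of the random walk on a network governs its relaxation time and its expansion. The standard benchmark for an observed network is a random graph with the same degrees. Observed degrees are typically small on average, very unequal and heavy-tailed. One would therefore like to know the spectral gap of a sparse random graph without assumptions on its large degrees.

Throughout, $\mathbf d=(d_1,\dots,d_n)'$, $n\ge2$, is a vector of positive integers with even sum $N$. We consider a sequence of such vectors with $N\to\infty$ and suppress its index. We write $n_k$ for the number of vertices of degree $k$, and $D=\operatorname{diag}(d_1,\dots,d_n)$. Let $A$ be the adjacency matrix of a random multigraph with degrees $\mathbf d$. The eigenvalues of $A$ and of
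$$R=D^{-1/2}AD^{-1/2}$$
are denoted by $\lambda_{(1)}\ge\dots\ge\lambda_{(n)}$ and $1=\mu_{(1)}\ge\dots\ge\mu_{(n)}$, respectively. The $\mu_{(i)}$ are also the eigenvalues of the transition matrix $D^{-1}A$. For $\tau>2$ put
$$\rho_\tau=\frac{2\sqrt{\tau-1}}{\tau}.$$

We use $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\preceq$ for the semidefinite order. "With high probability" (w.h.p.) means with probability tending to one.

### 1.1. The case of equal degrees

Alon [A] conjectured, and Friedman [F] proved, that a random $d$-regular graph with fixed $d\ge3$ satisfies
$$\max(\mu_{(2)},-\mu_{(n)})\xrightarrow{\mathbb P}\rho_d .\tag{1.1}$$
Other proofs are given in [B] and [CGTV], and the fluctuations were identified in [HMY]. Analogues hold for random lifts of a fixed graph [BC] and for bipartite biregular graphs [BDH]. In all these models the universal cover is a fixed tree.

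By a different method, Marcus, Spielman and Srivastava [MSS] proved that bipartite Ramanujan multigraphs of every degree and size exist. Their argument produces one good graph and does not describe a typical one.

### 1.2. The case of unequal degrees

With unequal degrees the local limit is a random tree. From a non-rigorous analysis of this tree, Samukhin, Dorogovtsev and Mendes [SDM] concluded that the edge of the spectrum depends only on the minimum degree $\delta$, and equals $\rho_\delta$ even for power-law degrees. The local limit says nothing about a few outlying eigenvalues, so it does not determine the spectral gap. This leaves the following problem.

> Does (1.1) hold for random graphs with unequal degrees, with $d$ replaced by the minimum degree?

The results known to us fall into three groups.

* For graphs with given expected degrees, a sharp constant is available when the smallest expected degree grows sufficiently fast [CLV].
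* For sparse graphs there are bounds up to constant factors. See [BFSU] for nearly regular degrees, [GMS] for power laws, and [CL, LLV] for pruned or regularized graphs.
* Sharp bounds exist for other operators, such as the non-backtracking matrix of the Erdős–Rényi graph [BLM] and the transition matrix of the directed configuration model [C]; see also [BZ].

To our knowledge the problem has been open even when all degrees are 3 or 4. We answer it affirmatively.

### 1.3. The link with sample correlation matrices

Regard the vertex-edge incidence matrix of a simple graph as a data matrix. Its non-normalized sample covariance matrix is $D+A$, and its sample correlation matrix is $I+R$.

For iid data, Heiny and Mikosch [HM] studied the extreme eigenvalues of the correlation matrix directly, without comparing it to the covariance matrix, whose top eigenvalues are driven by heavy tails. Their Path-Shortening Algorithm uses the unit length of the normalized rows to erase runs of equal indices from a trace and to sum out indices one by one.

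We too work directly with the normalized matrix. Normalization lets us cut a vertex of large degree into bounded pieces at no cost. We then pass to non-backtracking walks, a step that resembles erasing runs, by deleting the diagonal of the Gram matrix of the normalized data. Finally, the normalization bounds the sum of squares in each remaining row, so that paths can be shortened one index at a time.

The pairing of half-edges lacks the independence used in [HM], and we do not take moments of order $\log n$. Paths of bounded length, together with a real-rootedness theorem from [MSS], show that the desired bound holds with probability at least $e^{-o(N)}$. A concentration argument then gives it, up to an arbitrarily small error, with high probability.

### 1.4. About this paper

Section 2 describes the models and our one assumption on them. The results are stated in Section 3. Section 4 contains the estimate of probability $e^{-o(N)}$. The two theorems are proved in Sections 5 and 6, and two analytic lemmas are collected in the Appendix. Friedman's theorem is not used, so the argument also gives a short proof of (1.1).

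## 2. Assumptions

### 2.1. Pairings

Partition the set $\{1,\dots,N\}$ of *half-edges* into sets $H_1,\dots,H_n$ with $|H_v|=d_v$. Let $X$ be the $n\times N$ matrix with entries $X_{ve}=\mathbf 1_{\{e\in H_v\}}$.

A *pairing* $M$ is a partition of the half-edges into pairs. We write $M(e)$ for the partner of $e$, and we identify $M$ with its symmetric permutation matrix. The associated multigraph has adjacency matrix $A=XMX'$, in which a loop counts twice.

A *switching* replaces two pairs $\{e,f\},\{e',f'\}$ by $\{e,e'\},\{f,f'\}$. We write $\mathbb P_0$ and $\mathbb E_0$ when $M$ is uniform among all pairings.

### 2.2. Condition $(C_L)$

Our results hold for every random pairing with the following property.

*There is a sequence $L$ with $1\le L=o(N)$ such that*
$$\mathbb P\big(\{e,f\}\in M\mid F\subset M\big)\le\frac1{N-2|F|-L}\tag{$C_L$}$$
*whenever $F$ is a set of disjoint pairs with $\mathbb P(F\subset M)>0$ and $2|F|<N-L$, and $e\ne f$ are not covered by $F$.*

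**Example 2.1 (Configuration model).** The uniform pairing satisfies $(C_L)$ with $L=1$, whatever the degrees are.

The next two examples use a standard switching argument. Let $M$ be uniform on a nonempty class $\mathcal C$ of pairings. Suppose that, for each $M\in\mathcal C$ and $\{e,f\}\in M$, all but at most $L$ choices of the half-edge $e'$ give a switching that stays in $\mathcal C$.

Then each member of $\mathcal C$ containing $F$ and $\{e,f\}$ can be switched to at least $N-2|F|-L$ members containing $F$. The original pairing and $e'$ can be recovered from the new partners of $e$ and $f$. Hence the inequality in $(C_L)$ holds.

**Example 2.2 (Uniform simple graphs).** Let $J$ be the sum of the $\min(n,\max_vd_v)$ largest degrees, and assume
$$J=o(N).\tag{2.1}$$
This condition is taken from the work of Gao and Ohapkin [GO] on subgraph probabilities. Let $\mathcal C$ consist of the pairings without loops or multiple edges. Every simple graph with degrees $\mathbf d$ arises from $\prod_vd_v!$ of them, so the resulting graph is uniform.

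Let $u,v,u',v'$ be the vertices of $e,f,e',f'$. The switching stays in $\mathcal C$ if $u'$ is neither $u$ nor a neighbor of $u$, and $v'$ is neither $v$ nor a neighbor of $v$. This excludes at most $4J$ choices of $e'$. Thus $(C_L)$ holds with $L=4J$.

Applied to a loop or a multiple edge, the same operation increases the number of adjacent pairs of distinct vertices. So $\mathcal C$ is nonempty once $4J<N$.

For every $K>0$ we have $J\le K\max_vd_v+\sum_vd_v\mathbf 1_{\{d_v>K\}}$. Consequently (2.1) holds almost surely for iid degrees with finite mean, with one degree increased by 1 if parity requires it. This includes the power laws with finite mean and infinite variance.

**Example 2.3 (Regular graphs of large girth).** Let all degrees equal a fixed $d\ge3$, and let $g\ge3$ satisfy $(d-1)^g=o(n)$. Let $\mathcal C$ consist of the pairings of girth at least $g$. It is nonempty for all large even $n$ by the theorem of Erdős and Sachs [ES].

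In the notation above, require $u'$ to be at distance greater than $g+1$ from $u$. This excludes $O((d-1)^g)$ choices. After the switching, a cycle through a new edge contains either an old path from $\{u,v\}$ to $\{u',v'\}$, or an old path from $u$ to $v$ that avoids the edge $uv$. Either path has length at least $g-1$. The girth therefore remains at least $g$, and $(C_L)$ holds.

## 3. Main results

For a fixed real number $\tau>2$ let $D_\tau=\operatorname{diag}(d_v\vee\tau)$, and define
$$R_\tau=D_\tau^{-1/2}AD_\tau^{-1/2},\qquad \bar R_\tau=D_\tau^{-1/2}\Big(A-\frac{\mathbf d\mathbf d'}N\Big)D_\tau^{-1/2}.$$
If all degrees are at least $\tau$, then $R_\tau=R$. If all degrees are at most $\tau$, then $R_\tau=A/\tau$.

**Theorem 3.1 (Norm bound).** *Assume $(C_L)$. For every $\tau>2$ and $\varepsilon>0$,*
$$\mathbb P\big(\|\bar R_\tau\|>\rho_\tau+\varepsilon\big)\to0 .$$

**Theorem 3.2 (Limit of the spectrum).** *Assume $(C_L)$, and let $\tau\ge3$ be an integer with $\liminf n_\tau/N>0$. Remove the largest eigenvalue of $R_\tau$. The set of the remaining $n-1$ eigenvalues converges in probability to $[-\rho_\tau,\rho_\tau]$ in the Hausdorff distance.*

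The first part of the next corollary solves the problem of Section 1.2.

**Corollary 3.3 (Limits of the extreme eigenvalues).** *Assume $(C_L)$, and fix integers $\delta,\Delta\ge3$ and $\varepsilon>0$.*

1. *If all degrees are at least $\delta$, then $\max(\mu_{(2)},-\mu_{(n)})\le\rho_\delta+\varepsilon$ w.h.p. If also $\liminf n_\delta/N>0$, then*
$$\mu_{(2)}\xrightarrow{\mathbb P}\frac{2\sqrt{\delta-1}}\delta,\qquad \mu_{(n)}\xrightarrow{\mathbb P}-\frac{2\sqrt{\delta-1}}\delta,$$
*and the second smallest eigenvalue of $D-A$ converges in probability to $\delta-2\sqrt{\delta-1}$.*

2. *If all degrees are at most $\Delta$, then $\max(\lambda_{(2)},-\lambda_{(n)})\le2\sqrt{\Delta-1}+\varepsilon$ w.h.p. If also $\liminf n_\Delta/N>0$, then*
$$\lambda_{(2)}\xrightarrow{\mathbb P}2\sqrt{\Delta-1},\qquad\lambda_{(n)}\xrightarrow{\mathbb P}-2\sqrt{\Delta-1}.$$

**Remark 3.4.** Take a uniform simple graph whose degrees are an iid sample from a law with finite mean and smallest atom $\delta\ge3$. Its spectral gap converges in probability to $1-\rho_\delta$. No other feature of the law enters the limit.

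Theorem 3.2 also applies, for every integer $\tau\ge3$, to the Erdős–Rényi graph $G(n,c/n)$ with its isolated vertices deleted. Indeed, this graph is uniform given its degrees.

**Remark 3.5.** For simple graphs some restriction like (2.1) is necessary. There is only one simple graph with degrees $(n-1,n-1,n-1,3,\dots,3)$, and it has $\mu_{(n)}\to-1$. We also stress that $\tau$ is fixed and that we claim no rate of convergence.

### 3.1. A remark on graphs of large girth

Example 2.3 and Corollary 3.3 give the following.

**Corollary 3.6.** *Fix $d\ge3$ and $\varepsilon>0$. Let $n\to\infty$ through even integers, and let $g\ge3$ satisfy $\log_{d-1}n-g\to\infty$. Among the labeled $d$-regular graphs on $n$ vertices with girth at least $g$, the proportion with*
$$\max(\lambda_{(2)},-\lambda_{(n)})\le2\sqrt{d-1}+\varepsilon$$
*tends to one.*

This does not follow from (1.1), since graphs of growing girth form a vanishing fraction of all regular graphs. Ramanujan graphs of logarithmic girth are known for special degrees [LPS]. For general $d$, Paredes [P] obtained almost Ramanujan graphs of girth $\Omega(\log_{d-1}n)$. Corollary 3.6 reaches $(1-o(1))\log_{d-1}n$ for every $d$.

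## 4. Technical results

Put
$$Y=D_\tau^{-1/2}X,\qquad \Pi=I-\mathbf 1\mathbf 1'/N,$$
where $\mathbf 1\in\mathbb R^N$ is the vector of ones. The rows of $Y$ have disjoint supports and length at most one, so $\|Y\|\le1$. Since $M\mathbf 1=\mathbf 1$,
$$R_\tau=YMY',\qquad \bar R_\tau=Y(M-\mathbf 1\mathbf 1'/N)Y'=Y\Pi M\Pi Y'.\tag{4.1}$$
In particular $\|\bar R_\tau\|\le1$.

In this section $M$ is uniform and all degrees are at most a constant $\Delta_0$. We prove the following statement.

**Proposition 4.1.** *For every $r>\rho_\tau$ and $\sigma\in\{-1,1\}$,*
$$\mathbb P_0\big(\sigma\bar R_\tau\preceq rI\big)\ge e^{-o(N)}.$$

### 4.1. Erasing runs

The function $a\mapsto a+(1-a^2)/(a\tau)$ equals $\rho_\tau$ at $a=(\tau-1)^{-1/2}$. We can therefore fix $a\in(0,1)$ such that
$$\theta:=a^2(\tau-1)<1,\qquad a+\frac{1-a^2}{a\tau}\le r .$$

The matrix $G=Y'Y$ has entries $G_{ef}=1/(d_v\vee\tau)$ for $e,f\in H_v$, and all its other entries vanish. Define
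$$W=a\tau\,(G-\operatorname{diag}G).$$
It has three properties:
$$\sum_fW_{ef}^2\le\theta\quad\text{for all }e,\qquad W+aI\succeq a\tau G,\qquad\|W\|\le\tau .\tag{4.2}$$
For $e\in H_v$ the sum equals $a^2\tau^2(d_v-1)/(d_v\vee\tau)^2$, and $(x-1)/x^2$ decreases for $x\ge2$. This gives the first property. The second follows from $G_{ee}\le1/\tau$, and the third from the row sums of $W$.

On the space $V=\mathbf 1^\perp$, of dimension $N-1$, consider the symmetric operators
$$S=\sigma M|_V,\qquad\widehat W=\Pi W|_V .$$
We have $S^2=I$, and the spectrum of $S$ is non-random. Let $\nu(\cdot)$ denote the number of strictly negative eigenvalues. The next lemma is a one-sided substitute for the Ihara–Bass formula [Ba].

**Lemma 4.2.** *If $\nu(S-\widehat W)=\nu(S)$, then $\sigma\bar R_\tau\preceq rI$.*

*Proof.* Let $x\in\mathbb R^n$ be a unit vector and put $h=\Pi Y'x$. Then $\|h\|\le1$, and $\sigma x'\bar R_\tau x=h'Sh$ by (4.1). Since $G\succeq Y'xx'Y$, (4.2) gives
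$$S-\widehat W\preceq S+aI-a\tau hh'\preceq S+aI\qquad\text{on }V.$$
Both outer operators have $\nu(S)$ negative eigenvalues, so the middle one has as many. As $(S+aI)^{-1}=(S-aI)/(1-a^2)$, it follows that
$$0\le\frac{\det(S+aI-a\tau hh')}{\det(S+aI)}=1-\frac{a\tau}{1-a^2}\big(h'Sh-a\|h\|^2\big).$$
Hence $h'Sh\le a+(1-a^2)/(a\tau)\le r$. ∎

### 4.2. Two moments of a determinant

For $0\le t\le1$ let
$$Z(t)=\det(I-tS\widehat W),$$
the determinant being taken on $V$. Moments of reversed characteristic polynomials have been used to bound spectral radii in [BCG] and [MR]. We need only a very rough bound on the second moment.

For the first moment we use the quadrature formula of [MSS], derived through exterior powers as in [HPS].

**Lemma 4.3.** *For large $N$, we have $\mathbb E_0[Z(t)]\ge1/2$ for all $t\in[0,1]$.*

*Proof.* Write $s_k(\cdot)$ for the $k$-th elementary symmetric function of the eigenvalues. We have
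$$Z(t)=\sum_{k=0}^{N-1}(-t)^k\operatorname{tr}\big(\wedge^kS\cdot\wedge^k\widehat W\big).$$
The law of $M$ is invariant under conjugation by permutations. So $\mathbb E_0[\wedge^kS]$ commutes with the action of the symmetric group on $\wedge^kV$. This representation is irreducible over $\mathbb C$ [FH, Proposition 3.12]. By Schur's lemma,
$$\mathbb E_0[\wedge^kS]=c_kI,\qquad c_k=s_k(S)\Big/\binom{N-1}k.$$

Put $m=N/2$. The operator $M|_V$ has $m-1$ eigenvalues equal to $1$ and $m$ equal to $-1$. Hence
$$\sum_k\binom{N-1}kc_kz^k=(1-z^2)^{m-1}(1-\sigma z),\tag{4.3}$$
and $\mathbb E_0[Z(t)]=\sum_k(-1)^kc_k\,s_k(t\widehat W)$.

Because $\operatorname{tr}W=0$, we have $|\operatorname{tr}\widehat W|=|\mathbf 1'W\mathbf 1|/N\le\tau$. Moreover $\|\widehat W\|\le\tau$ and $\operatorname{tr}\widehat W^2\le\theta N$ by (4.2). Lemma A.1, applied to the eigenvalues of $t\widehat W$, finishes the proof. ∎

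**Lemma 4.4.** $\mathbb E_0[Z(1)^2]\le e^{o(N)}$.

*Proof.* Fix $k\ge1$. Constants $C_k$ depend only on $k,\tau,\Delta_0$ and may change from line to line.

Let $B=\sigma MW$ and $\widehat B=\sigma M\Pi W\Pi$, so that $Z(1)=\det(I-\widehat B)$ on $\mathbb R^N$. Both matrices have norm at most $\tau$, and their difference has rank at most two. Thus $\widehat B^j-B^j$ has rank at most $2j$ and norm at most $2\tau^j$. Lemma A.2 applied to $\widehat B$ yields
$$\log|Z(1)|\le\sum_{j=1}^{2k-1}|\operatorname{tr}B^j|+4k\|B^k\|_F^2+C_k .\tag{4.4}$$

The entries of $B^j$ are sums over paths:
$$(B^j)_{e_0e_j}=\sigma^j\sum_{e_1,\dots,e_{j-1}}W_{M(e_0)e_1}W_{M(e_1)e_2}\cdots W_{M(e_{j-1})e_j}.$$
In a nonzero term, $e_l$ and $M(e_{l-1})$ are distinct half-edges of the same vertex. Therefore $e_0,\dots,e_{j-1}$ describe a non-backtracking walk.

Call a cycle *short* if its length is at most $2k$; loops and double edges count as cycles. Call a half-edge *good* if no short cycle comes within distance $2k$ of its vertex.

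In a forest, a non-backtracking walk is determined by its endpoints. Hence, if $e_0$ is good, then $(B^j)_{e_0e_0}=0$ for $1\le j<2k$, and each entry $(B^k)_{e_0e_k}$ contains at most one nonzero term. Consequently
$$\sum_{e_k}(B^k)_{e_0e_k}^2=\sum_{e_1,\dots,e_k}W_{M(e_0)e_1}^2\cdots W_{M(e_{k-1})e_k}^2\le\theta^k .$$
In the last step we shortened the path by summing out $e_k,e_{k-1},\dots,e_1$ in turn, using (4.2). For an arbitrary half-edge $e$ we still have $|(B^j)_{ee}|\le\tau^j$ and $\sum_f(B^k)_{ef}^2\le\tau^{2k}$.

Let $\zeta$ be the largest size of a family of vertex-disjoint short cycles. Every short cycle meets such a largest family, and the degrees are bounded. So at most $C_k\zeta$ half-edges are not good, and (4.4) becomes
$$\log|Z(1)|\le4k\theta^kN+C_k(1+\zeta).\tag{4.5}$$

There are at most $(N\Delta_0)^l$ possible cycles of length $l$. A given set of $s\le N/4$ disjoint pairs lies in $M$ with probability at most $(2/N)^s$. Counting ordered families of disjoint cycles, we get
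$$\mathbb P_0(\zeta\ge j)\le\frac1{j!}\Big(\sum_{l=1}^{2k}(2\Delta_0)^l\Big)^j=\frac{C_k^j}{j!},\qquad j\le j_0:=\lfloor N/(8k)\rfloor .$$
Since $\zeta\le N$, every fixed $c>0$ satisfies
$$\mathbb E_0[e^{c\zeta}]\le\exp(e^cC_k)+e^{cN}C_k^{j_0}/j_0!=O(1).$$
Now (4.5) gives $\limsup N^{-1}\log\mathbb E_0[Z(1)^2]\le8k\theta^k$. Let $k\to\infty$. ∎

### 4.3. Proof of Proposition 4.1

A *random swap* is a random permutation matrix that equals a prescribed transposition with some probability $u\in[0,1]$, and equals the identity otherwise. We use two results of Marcus, Spielman and Srivastava [MSS, Section 3].

**(a)** A uniform permutation matrix has the law of a finite product of independent random swaps.

**(b)** Let $A_1,A_2$ be real symmetric matrices, and let $T$ be any finite product of independent random swaps. Then the polynomial $\mathbb E[\det(zI-A_1-TA_2T')]$ has only real roots.

By (a) we may write $M=TM_0T'$, where $M_0$ is a fixed pairing and $T=T_\ell\cdots T_1$ is a product of independent random swaps with probabilities $\mathbf u^0\in[0,1]^\ell$. Let $\mathbb E_{\mathbf u}$ denote expectation when these probabilities are replaced by $\mathbf u\in[0,1]^\ell$. Define
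$$q_{\mathbf u,t}(z)=\mathbb E_{\mathbf u}\big[\det(zI-S+t\widehat W)\big].$$

Apply (b) with $A_1=-t\Pi W\Pi$ and $A_2=\sigma M_0$. It shows that $(z-\sigma)q_{\mathbf u,t}(z)$ has only real roots. Thus $q_{\mathbf u,t}$ is a monic real-rooted polynomial of degree $N-1$, and it depends continuously on $(\mathbf u,t)$. Furthermore
$$q_{\mathbf u,t}(0)=\det(-S)\,\mathbb E_{\mathbf u}[Z(t)],$$
where $\det(-S)=\pm1$ is non-random. We conclude:

$(*)$ *The number of negative roots of $q_{\mathbf u,t}$ is constant along any continuous path of parameters on which $\mathbb E_{\mathbf u}[Z(t)]>0$.*

At $(\mathbf u^0,0)$ this number is $\nu(S)$. By Lemma 4.3 and $(*)$, it is still $\nu(S)$ at $(\mathbf u^0,1)$ when $N$ is large.

Now reveal the swaps one at a time. Obtain $\mathbf u^j$ from $\mathbf u^0$ by replacing the first $j$ coordinates with the outcomes, $0$ or $1$, of $T_1,\dots,T_j$. Then
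$$Z_j:=\mathbb E_{\mathbf u^j}[Z(1)]=\mathbb E_0[Z(1)\mid T_1,\dots,T_j],\qquad 0\le j\le\ell,$$
is a martingale with $Z_0\ge1/2$ and $Z_\ell=Z(1)$. Let $\Omega$ be the event that all $Z_j$ are positive.

The function $\mathbf u\mapsto\mathbb E_{\mathbf u}[Z(1)]$ is affine in each coordinate. On $\Omega$ it is therefore positive along the polygonal path $\mathbf u^0,\mathbf u^1,\dots,\mathbf u^\ell$. The final polynomial $q_{\mathbf u^\ell,1}$ is the characteristic polynomial of the realized operator $S-\widehat W$. By $(*)$, we have $\nu(S-\widehat W)=\nu(S)$ on $\Omega$. Lemma 4.2 then gives $\sigma\bar R_\tau\preceq rI$ on $\Omega$.

It remains to bound the probability of $\Omega$. Stop the martingale when it first becomes nonpositive, or at time $\ell$. Optional stopping and the Cauchy–Schwarz inequality give
$$\tfrac12\le Z_0\le\mathbb E_0[Z(1)\mathbf 1_\Omega]\le\big(\mathbb E_0[Z(1)^2]\;\mathbb P_0(\Omega)\big)^{1/2}.$$
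By Lemma 4.4, $\mathbb P_0(\Omega)\ge e^{-o(N)}$. ∎

## 5. Proof of Theorem 3.1

### 5.1. Removing large degrees

Let $\kappa=\lceil\tau\rceil$. Cut every set $H_v$ with $d_v\ge2\kappa$ into pieces of sizes between $\kappa$ and $2\kappa-1$. Regard the pieces as new vertices, with degrees $\tilde d_u$ and normalized matrix $\widetilde Y$.

For $x\in\mathbb R^n$ put $\tilde x_u=x_v(\tilde d_u/d_v)^{1/2}$ when $u$ is a piece of $v$; an uncut vertex is its own only piece. Then
$$\|\tilde x\|=\|x\|,\qquad\widetilde Y'\tilde x=Y'x .$$
By (4.1), cutting cannot decrease $\|\bar R_\tau\|$. It also preserves $(C_L)$, which concerns only the pairing.

For the rest of this section we may thus assume that all degrees are at most $\Delta_0=2\kappa$. Fix $\eta\in(0,1)$ and $\sigma\in\{-1,1\}$, and put $r=(1+\eta)\rho_\tau$.

### 5.2. Bounded vectors

The first assertion of the next lemma is standard; see [W].

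**Lemma 5.1.** *Let $\Phi$ be a function of the pairing that changes by at most a constant $c$ under any switching. Then*
$$\mathbb P_0\big(|\Phi-\mathbb E_0\Phi|\ge x\big)\le2e^{-x^2/(c^2N)},\qquad x\ge0.\tag{5.1}$$
*Under $(C_L)$ we have $\mathbb E|\Phi-\mathbb E_0\Phi|=o(N)$. No bound on the degrees is needed.*

*Proof.* Reveal $M$ by repeatedly exposing the partner of the smallest uncovered half-edge. Let $F_j$ consist of the first $j$ pairs, and put $\phi(F)=\mathbb E_0[\Phi\mid F\subset M]$.

Given $F_j$, the next half-edge $e$ has $s=N-2j-1$ possible partners $f$. The number $\phi(F_j)$ is the average of the $s$ values $\phi(F_j\cup\{\{e,f\}\})$. Any two of these values differ by at most $c$, because exchanging the two candidate partners is a switching and gives a bijection between the completions. The Azuma–Hoeffding inequality gives (5.1).

Under $(C_L)$, let $p_f$ be the conditional probability that the partner is $f$. If $s\ge L$, then $p_f\le1/(s+1-L)$. The total variation distance from the uniform choice is then
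$$\sum_{f:\,p_f>0}p_f\Big(1-\frac1{sp_f}\Big)_+\le\frac Ls .$$
Summing the expected increments of $\phi(F_j)$, we obtain
$$|\mathbb E\Phi-\mathbb E_0\Phi|\le c\sum_{s=1}^N\min(1,L/s)\le cL\big(1+\log(N/L)\big)=o(N).$$
Apply this bound to the function $|\Phi-\mathbb E_0\Phi|$, whose $\mathbb P_0$-mean is $O(\sqrt N)$ by (5.1). ∎

Now take
$$\Phi(M)=\max_{x\in[-1,1]^n}\big(\sigma x'\bar R_\tau x-r\|x\|^2\big)\ge0 .$$
The entries of $Y'x$ are bounded by one. By (4.1), a switching therefore changes $\Phi$ by at most $8$. Proposition 4.1 and (5.1) give
$$e^{-o(N)}\le\mathbb P_0(\Phi=0)\le2\exp\big(-(\mathbb E_0\Phi)^2/(64N)\big).$$
Hence $\mathbb E_0\Phi=o(N)$. This way of using concentration to improve a subexponential probability goes back to Frieze [Fr]. By the second assertion of Lemma 5.1,
$$\Phi/N\xrightarrow{\mathbb P}0\qquad\text{under }(C_L).\tag{5.2}$$

### 5.3. Vectors of small support

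The next lemma is related to Hayes' eigenvalue bound for graphs of small density [H].

**Lemma 5.2.** *There is $c_0>0$ such that, w.h.p., $|x'R_\tau x|\le r\|x\|^2$ for all $x$ with at most $c_0N$ nonzero coordinates.*

*Proof.* Let $\mathcal E(U)$ be the number of edges with both ends in the vertex set $U$, counting loops and multiplicities. We first show that w.h.p.
$$\mathcal E(U)\le(1+\eta)|U|\qquad\text{whenever }|U|\le c_0N .\tag{5.3}$$

Let $c_0\le\min(1/16,1/(2\Delta_0))$, $1\le s\le c_0N$, and $j=\lceil(1+\eta)s\rceil\le2s$. A set of $s$ vertices carries at most $2^{\Delta_0s}(\Delta_0s)^j$ sets of $j$ disjoint pairs. Once $L\le N/4$, condition $(C_L)$ shows that each of them lies in $M$ with probability at most $(2/N)^j$.

The probability that (5.3) fails for some set of size $s$ is therefore at most
$$\Big(\frac{eN}s\Big)^s2^{\Delta_0s}\Big(\frac{2\Delta_0s}N\Big)^{(1+\eta)s}\le\big(C(s/N)^\eta\big)^s,$$
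where $C$ depends only on $\Delta_0$. Decrease $c_0$ so that $Cc_0^\eta\le1/2$. The sum over $s\le c_0N$ then tends to zero by dominated convergence. This proves (5.3).

Assume (5.3), and let $x$ have at most $c_0N$ nonzero coordinates. Put $\phi_v=|x_v|/\sqrt{d_v\vee\tau}$ and $b=\sqrt{\tau-1}>1$. For every edge $uv$,
$$2\phi_u\phi_v\le b^{-1}\max(\phi_u^2,\phi_v^2)+b\min(\phi_u^2,\phi_v^2)
=\frac{\phi_u^2+\phi_v^2}b+\Big(b-\frac1b\Big)\min(\phi_u^2,\phi_v^2).$$
Applying (5.3) to the level sets of $\phi$ gives
$$\sum_{\text{edges }uv}\min(\phi_u^2,\phi_v^2)=\int_0^\infty\mathcal E(\{v:\phi_v^2>t\})\,dt\le(1+\eta)\sum_v\phi_v^2 .$$
We also have $\sum_vd_v\phi_v^2\le\|x\|^2$ and $\sum_v\phi_v^2\le\|x\|^2/\tau$. Hence
$$|x'R_\tau x|\le\sum_{\text{edges }uv}2\phi_u\phi_v\le(1+\eta)\Big(\frac1b+\frac{b-1/b}\tau\Big)\|x\|^2=(1+\eta)\rho_\tau\|x\|^2 .\qquad∎$$

### 5.4. General vectors

Treating small and large coordinates separately goes back to Kahn and Szemerédi [FKS]. We leave a gap between the two ranges, so that the constant $r$ is preserved.

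Work on the event of Lemma 5.2. Fix an integer $K\ge2$ with $K^{-2}\le c_0$, and let $\|x\|^2=N$. The sets
$$\{v:K^j<|x_v|\le K^{j+1}\},\qquad j=1,\dots,K^2,$$
are disjoint. So for some $j$ the restriction $w$ of $x$ to the $j$-th set satisfies $\|w\|^2\le N/K^2$.

Write $x=y+w+z$, where $y$ keeps the coordinates with $|x_v|\le K^j$ and $z$ keeps those with $|x_v|>K^{j+1}$. Then $\|z\|_1\le N/K^{j+1}$, and $z$ has at most $c_0N$ nonzero coordinates. We bound four contributions.

First, since $\|\bar R_\tau\|\le1$, deleting $w$ changes $x'\bar R_\tau x$ by at most $2\|w\|\|x\|\le2N/K$.

Second, the definition of $\Phi$, applied to $y/K^j$, gives
$$\sigma y'\bar R_\tau y\le r\|y\|^2+K^{2j}\Phi .$$

Third, Lemma 5.2 and (4.1) give
$$|z'\bar R_\tau z|\le r\|z\|^2+\|Y'z\|_1^2/N\le r\|z\|^2+\Delta_0^2N/K .$$

Fourth, $M-\mathbf 1\mathbf 1'/N$ has norm at most two on $\ell^1$, so
$$|y'\bar R_\tau z|\le2\|Y'y\|_\infty\|Y'z\|_1\le2K^j\Delta_0\|z\|_1\le2\Delta_0N/K .$$

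Since $\|y\|^2+\|z\|^2\le N$, these bounds imply, for all such $x$ simultaneously,
$$\frac{\sigma x'\bar R_\tau x}{\|x\|^2}\le(1+\eta)\rho_\tau+\frac{2+4\Delta_0+\Delta_0^2}K+K^{2K^2}\frac\Phi N .$$
Given $\varepsilon>0$, choose $\eta$ small and then $K$ large, so that the first two terms add up to at most $\rho_\tau+\varepsilon/2$. By (5.2), the last term is at most $\varepsilon/2$ w.h.p. Taking both signs $\sigma$ proves Theorem 3.1. ∎

## 6. Proof of Theorem 3.2

We return to the original, uncut degrees. The matrix $R_\tau-\bar R_\tau$ is positive semidefinite of rank one. So every eigenvalue of $R_\tau$, except possibly the largest, lies in
$$[-\|\bar R_\tau\|,\ \|\bar R_\tau\|].\tag{6.1}$$
In view of Theorem 3.1, it remains to show that the eigenvalues become dense in $[-\rho_\tau,\rho_\tau]$. Removing one eigenvalue does not affect this property.

Fix $k\ge4$. Explore the graph breadth-first from a vertex $v$, exposing the partners of all half-edges at vertices of depth less than $k$. Call $v$ a *center* if $d_v=\tau$ and every step of the exploration reaches a new vertex of degree $\tau$. Let $\Psi$ be the number of centers.

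A successful exploration has a fixed number $s=s(\tau,k)$ of steps. Hence, for large $N$ and some $c>0$,
$$\mathbb E_0\Psi\ge n_\tau\Big(\frac{\tau(n_\tau-s)}N\Big)^s\ge cN.$$

If a switching destroys a center $v$, then one of the two removed pairs belongs to the explored tree. So $v$ is joined to one of at most four vertices by a path of length at most $k$ through vertices of degree $\tau$. The reverse of a switching is again a switching. Therefore $\Psi$ changes by at most $4\tau^{k+1}$ under any switching. By Lemma 5.1, a center exists w.h.p.

Take a center, and let $b=\sqrt{\tau-1}$ and $\vartheta\in[0,\pi]$. Define $x\in\mathbb C^n$ by $x_u=b^{-j}e^{ij\vartheta}$ if $u$ has depth $j\in\{1,\dots,k-1\}$, and by $x_u=0$ otherwise. There are $\tau b^{2(j-1)}$ vertices of depth $j$, so $\|x\|^2\ge k-1$.

The equation $(Ax)_u=2b\cos\vartheta\,x_u$ holds at every vertex except those of depths $0,1,k-1,k$. Each of these four levels contributes at most a constant, depending only on $\tau$, to the squared error. Thus
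$$\|Ax-2b\cos\vartheta\,x\|\le C_\tau k^{-1/2}\|x\|.\tag{6.2}$$

The support of $x$ and all its neighbors have degree $\tau$, so $R_\tau x=Ax/\tau$. By (6.2), the symmetric matrix $R_\tau$ has an eigenvalue within $C_\tau k^{-1/2}$ of $\rho_\tau\cos\vartheta$, for every $\vartheta$. Since $k$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 3.3.* The assertions about $\mu_{(i)}$ and $\lambda_{(i)}$ follow from (6.1) and the two theorems, with $\tau=\delta$ and $\tau=\Delta$, respectively.

It remains to treat $D-A$. If $\sum_vx_v=0$, then
$$x'(D-A)x\ge(1-\mu_{(2)})\min_c\sum_vd_v(x_v-c)^2\ge\delta(1-\mu_{(2)})\|x\|^2 .$$
This gives the lower bound. For the upper bound, take the vector in (6.2) with $\tau=\delta$ and $\vartheta=0$. It satisfies $Dx=\delta x$. So w.h.p. $D-A$ has an eigenvalue within $C_\delta k^{-1/2}$ of $\delta-2\sqrt{\delta-1}>0$. For large $k$ this eigenvalue is not the smallest one, which is zero. ∎

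## Appendix A

**Lemma A.1.** *Fix $\tau>0$ and $\theta\in(0,1)$. Let $N=2m$, and define $c_k$ by (4.3). For all large $N$,*
$$\sum_{k=0}^{N-1}(-1)^kc_k\,s_k(w_1,\dots,w_{N-1})\ge\tfrac12$$
*for all real $w_j$ with $\max_j|w_j|\le\tau$, $|\sum_jw_j|\le\tau$ and $\sum_jw_j^2\le\theta N$.*

*Proof.* Consider the probability density
$$\varphi(x)=\gamma_m(1+x^2)^{-m-1},\qquad\gamma_m=\frac{\Gamma(m+1)}{\sqrt\pi\,\Gamma(m+1/2)}\sim\sqrt{\frac N{2\pi}} .$$
By the beta integral, its even moments are
$$\beta_j=\int x^{2j}\varphi(x)\,dx=\prod_{l=1}^j\frac{2l-1}{2m-2l+1},\qquad0\le j\le m .$$
Comparing coefficients in (4.3) gives, for $0\le j\le m-1$,
$$c_{2j}=(-1)^j\frac{\binom{m-1}j}{\binom{2m-1}{2j}}=(-1)^j\beta_j,\qquad
c_{2j+1}=\sigma(-1)^{j+1}\frac{\binom{m-1}j}{\binom{2m-1}{2j+1}}=\sigma(-1)^{j+1}\beta_{j+1}.$$
In both cases $c_k=\int(ix)^k(1+i\sigma x)\varphi(x)\,dx$. The sum in the lemma therefore equals
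$$\int_{\mathbb R}(1+i\sigma x)\prod_{j=1}^{N-1}(1-ixw_j)\,\varphi(x)\,dx .\tag{A.1}$$

Put $\theta'=(1+\theta)/2$. For large $N$ we have $\sum_jw_j^2\le\theta'(N-1)$. By the inequality of arithmetic and geometric means, the modulus of the integrand is at most
$$\frac{\gamma_m}{1+x^2}\Big(\frac{1+\theta'x^2}{1+x^2}\Big)^{(N-1)/2}.$$
The region $|x|>1$ thus contributes an exponentially small amount. For $|x|\le1$ the bound is at most $\gamma_m\exp(-(1-\theta')(N-1)x^2/4)$.

Suppose the lemma fails along a sequence $N\to\infty$. Pass to a subsequence on which $N^{-1}\sum_jw_j^2\to\omega\in[0,\theta]$, and substitute $x=y/\sqrt N$. For fixed $y$,
$$\sum_j\log(1-ixw_j)=-ix\sum_jw_j+\frac{x^2}2\sum_jw_j^2+O(N|x|^3)\to\frac{\omega y^2}2 .$$
By dominated convergence, (A.1) tends to
$$\frac1{\sqrt{2\pi}}\int e^{-(1-\omega)y^2/2}\,dy=(1-\omega)^{-1/2}\ge1,$$
a contradiction. ∎

The last lemma is a standard type of estimate for regularized determinants.

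**Lemma A.2.** *For every square matrix $B$ and every $k\ge1$,*
$$\log|\det(I-B)|\le\sum_{j=1}^{2k-1}|\operatorname{tr}B^j|+2k\|B^k\|_F^2 .$$

*Proof.* Let $E(z)=(1-z)\exp(\sum_{j=1}^{2k-1}z^j/j)$. For $|z|\le1$ one has $|1-E(z)|\le|z|^{2k}$ [R, Lemma 15.8]. For $|z|>1$ one has $\log|E(z)|\le|z|+(2k-1)|z|^{2k}$. So $\log|E(z)|\le2k|z|^{2k}$ for all $z$.

Sum this inequality over the eigenvalues $z_l$ of $B$, and use Schur's inequality $\sum_l|z_l|^{2k}\le\|B^k\|_F^2$. ∎

## References

[A] N. Alon. Eigenvalues and expanders. *Combinatorica* 6 (1986).

[Ba] H. Bass. The Ihara–Selberg zeta function of a tree lattice. *Internat. J. Math.* 3 (1992).

[B] C. Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. *Ann. Sci. Éc. Norm. Supér.* 53 (2020).

[BCG] C. Bordenave, D. Chafaï and D. García-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* 182 (2022).

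[BC] C. Bordenave and B. Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. *Ann. of Math.* 190 (2019).

[BLM] C. Bordenave, M. Lelarge and L. Massoulié. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. *Ann. Probab.* 46 (2018).

[BZ] C. Bordenave and Y. Zhu. A second eigenvalue lower bound for the directed configuration model. arXiv:2611.07104.

[BDH] G. Brito, I. Dumitriu and K. D. Harris. Spectral gap in random bipartite biregular graphs and applications. *Combin. Probab. Comput.* 31 (2022).

[BFSU] A. Broder, A. Frieze, S. Suen and E. Upfal. Optimal construction of edge-disjoint paths in random graphs. *SIAM J. Comput.* 28 (1998).

[CGTV] C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026.

[CLV] F. Chung, L. Lu and V. Vu. Spectra of random graphs with given expected degrees. *Proc. Natl. Acad. Sci. USA* 100 (2003).

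[CL] A. Coja-Oghlan and A. Lanka. The spectral gap of random graphs with given expected degrees. *Electron. J. Combin.* 16 (2009).

[C] S. Coste. The spectral gap of sparse random digraphs. *Ann. Inst. Henri Poincaré Probab. Stat.* 57 (2021).

[ES] P. Erdős and H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. *Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe* 12 (1963).

[F] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. *Mem. Amer. Math. Soc.* 195 (2008).

[FKS] J. Friedman, J. Kahn and E. Szemerédi. On the second eigenvalue in random regular graphs. *Proc. STOC* (1989).

[Fr] A. Frieze. On the independence number of random graphs. *Discrete Math.* 81 (1990).

[FH] W. Fulton and J. Harris. *Representation Theory: A First Course.* Springer, 1991.

[GO] P. Gao and Y. Ohapkin. Subgraph probability of random graphs with specified degrees and applications to chromatic number and connectivity. *Random Structures Algorithms* 62 (2023).

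[GMS] C. Gkantsidis, M. Mihail and A. Saberi. Conductance and congestion in power law graphs. *Proc. SIGMETRICS* (2003).

[HPS] C. Hall, D. Puder and W. Sawin. Ramanujan coverings of graphs. *Adv. Math.* 323 (2018).

[H] T. Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. *Proc. FOCS* (2006).

[HM] J. Heiny and T. Mikosch. Almost sure convergence of the largest and smallest eigenvalues of high-dimensional sample correlation matrices. *Stochastic Process. Appl.* 128 (2018); arXiv:2001.11459.

[HMY] J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.

[LLV] C. M. Le, E. Levina and R. Vershynin. Concentration and regularization of random graphs. *Random Structures Algorithms* 51 (2017).

[LPS] A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. *Combinatorica* 8 (1988).

[MSS] A. Marcus, D. Spielman and N. Srivastava. Interlacing families IV: bipartite Ramanujan graphs of all sizes. *SIAM J. Comput.* 47 (2018); arXiv:1505.08010.

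[MR] S. Mohanty and A. Rajaraman. Eigenvalue bounds for random matrices via zerofreeness. Preprint (2025).

[P] P. Paredes. Spectrum preserving short cycle removal on regular graphs. *Proc. STACS* (2021).

[R] W. Rudin. *Real and Complex Analysis*, 3rd ed. McGraw-Hill, 1987.

[SDM] A. N. Samukhin, S. N. Dorogovtsev and J. F. F. Mendes. Laplacian spectra of, and random walks on, complex networks: are scale-free architectures really important? *Phys. Rev. E* 77 (2008), 036115.

[W] N. Wormald. Models of random regular graphs. In *Surveys in Combinatorics*, Cambridge Univ. Press, 1999.
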